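\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\TF}{\mathrm{TF}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the excess charge, the ionization energies and the size of
two-dimensional atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove the ionization conjecture for the many-body Schr\"odinger
operator of an atom whose electrons move in a plane and interact through the
potential $1/|x|$: a nucleus of charge $Z$ binds at most $Z+C$ electrons. We also
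determine the outer structure of such an atom. The neutral atom has radius of
order $Z$ and ionization energy of order $1/Z$. For $q$ spin states and
$1\ll m\ll Z$, the $m$th ionization energy is asymptotic to $\pi^2qm^2/(32Z)$,
and the density of the $m$-fold ion converges, after scaling, to an explicit
profile with a sharp edge. All results hold uniformly for atoms in planar layers
of width at most $Z^{-2}$.
\end{abstract}

\section{Introduction}

This paper deals with three questions about a nonrelativistic atom confined to a
plane: how many electrons it can bind, how much energy is needed to remove them,
and how large it is. The model is the Hamiltonian
\begin{equation}\label{eq:H2D}
\sum_{j=1}^N\Big(-\Delta_j-\frac{Z}{|x_j|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\,,
\qquad x_j\in\R^2,
\end{equation}
for fermions with $q$ spin states. Duclos, \v S\v tov\'\i\v cek and Tu\v sek
\cite{dst} showed that for $N=1$ this is the norm resolvent limit of an ordinary
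atom squeezed between two parallel walls. Their theorem is extended to all $N$ in
\cite{tusek}, where the question of the maximal ionization is left aside.

Let $N_c(Z)$ be the largest $N$ for which there is a ground state. The ionization
conjecture is the assertion that $N_c(Z)-Z$ is bounded. In three dimensions it
has a long history. Lieb's bound $N_c<2Z+1$ is proven in \cite{lieb84},
asymptotic neutrality in \cite{lsst}, and quantitative versions of it in
\cite{fs,sss}. Solovej \cite{solovej} settled the conjecture in Hartree-Fock
theory. A proof for the Schr\"odinger operator is given in the recent preprint
\cite{oa1}, along with the fact that the radius and the ionization energy of a
neutral atom are of order one. The corresponding Thomas-Fermi asymptotics are
derived in \cite{oa2}.

Much less is known about (\ref{eq:H2D}). Nam, Portmann and Solovej \cite{nps}
found the ground state energy up to $o(Z^2)$. They showed that $N_c(Z)=Z+o(Z)$,
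and that the radius of the neutral atom tends to infinity, with no rate. To our
knowledge these results have not been improved; for a relativistic planar model
a bound linear in $Z$ is obtained in \cite{hs}. The mechanism used in
\cite{solovej,oa1} is absent in the plane. It rests on the decay $|x|^{-4}$ of
the Thomas-Fermi potential, with a coefficient that does not depend on $Z$. In
the plane the screening is linear \cite{stern} and the Thomas-Fermi density
decays like $Z|x|^{-3}$. Moreover, for $|x|\gg Z^{1/3}$ this density is so low
that the correlation energy dominates the kinetic energy, and the Thomas-Fermi
equation cannot be expected to hold.

Our goal is to answer all three questions. We show in Theorem~\ref{thm:charge}
that
\[
N_c(Z)\le Z+C .
\]
According to Theorems~\ref{thm:energy} and \ref{thm:size}, the ionization energy
of the neutral atom lies between $c/Z$ and $C/Z$, and its radius between $cZ$ and
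$CZ$. For $1\ll m\ll Z$ and $1\ll R\ll Z$, the $m$th ionization energy and the
number of electrons of the neutral atom beyond the distance $R$ are asymptotic to
\[
\frac{\pi^2q}{32}\,\frac{m^2}{Z}\qquad\text{and}\qquad\frac{2}{q}\,\frac ZR\,,
\]
respectively. We also find the limiting shape of positive ions. The plane and the
layers of width $a\le Z^{-2}$ are treated together.

In the first part, Section~\ref{sec:local}, we regard the positions of the
electrons as random and study the electrostatic potential $\Phi$ which a
configuration generates in $\R^3$. The core of the atom is handled with the aid
of \cite{nps}. Seen from either side of the plane it is a dipole of strength
$2Z/q$. Outside the core no semiclassical approximation is used. If $\Phi$ is too
high somewhere, energy is gained by adding an electron, and if it is too low near
an electron, by removing that electron. Such configurations are classically
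forbidden, and an estimate of Agmon type \cite{agmon} shows that they are rare.
Thus the outer electrons behave like a conductor.

In the second part, Section~\ref{sec:global}, we compare $\Phi$ with the
potential of a dipole at the center of a conducting disk. The local errors are
summable over the dyadic scales, so that one application of the maximum principle
covers all distances at once. The comparison function is a superposition of
equilibrium potentials of disks, a device known from equilibrium problems with
external fields \cite{br}; see \cite{dosw} for a closely related problem.
Comparison arguments for screened potentials are central in \cite{solovej}, and
improbable configurations are also excluded by their energy cost in \cite{oa1}.
Our two final steps, which deduce a gap by inserting a distant electron and then
a tail bound from the gap, have counterparts in \cite{oa1} as well. No result of
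these papers is used.

\section{The screened potential of a confined atom}\label{sec:local}

\subsection{Notation}

We fix $q\in\mathbb N$. Positive constants $c$, $C$ depend only on $q$ and may
change from line to line. Throughout the paper,
\[
Z\ge1,\qquad 0\le a\le Z^{-2},\qquad p=2Z/q .
\]
Points of $\R^3$ are written as $x=(x',t)$, with $\varrho=|x'|$. The plane $t=0$
is called $\Pi$ and is identified with $\R^2$. The symbol $B(x,r)$ stands for an
open ball in $\R^3$, and $\DD_r=\{x\in\Pi;\,\varrho\le r\}$.

For $a>0$ put $\Omega_a=\R^2\times(-a/2,a/2)$ and $T=-\Delta_D-\pi^2/a^2$, where
$-\Delta_D$ is the Dirichlet Laplacian. For $a=0$ put $\Omega_0=\Pi$ and
$T=-\Delta$. To a function $f$ on $\R^2$ we associate
$f^a(x)=\sqrt{2/a}\,f(x')\cos(\pi t/a)$, with $f^0=f$. The Hamiltonian is the form
sum
\[
H_N=\sum_{j=1}^N\Big(T_j-\frac Z{|x_j|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\qquad\text{in }\ {\textstyle\bigwedge^N}L^2(\Omega_a;\mathbb C^q).
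\]
Let $E_N=\inf\sigma(H_N)$, $E_0=0$, and let $I_N=E_{N-1}-E_N$ be the ionization
energy. A ground state is a normalized eigenvector with the eigenvalue $E_N$,
which is allowed to lie at the threshold. By the HVZ theorem (see \cite{nps}; the
usual proof applies to the layer as well), $I_N\ge0$, and a ground state exists
if $I_N>0$.

We need two facts from \cite{dst}. First, the eigenvalues of $-\Delta-Z/\varrho$
in $L^2(\R^2)$ are $-Z^2/(2n-1)^2$, with multiplicities $2n-1$. Hence
$T-Z/\varrho\ge-Z^2$ and $I_N\le Z^2$. Second, by \cite[Lemma~5]{dst}, for
$0<a<1/2$,
\begin{equation}\label{eq:dst}
\langle f,\varrho^{-1}f\rangle-\langle f^a,|x|^{-1}f^a\rangle
\le Ca|\ln a|\,\langle f,(-\Delta+2)f\rangle .
\end{equation}

Given a ground state $\Psi$, let $\PP$ be the probability measure on the
configurations $X=(x_1,\dots,x_N)$ with the density $|\Psi|^2$, summed over the
spins. Let $\E$ be the expectation, and let $\rho_\Psi$ be the density on $\R^2$
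of the measure $\E\sum_j\delta_{x_j'}$. Put
\[
\Phi(x)=\frac Z{|x|}-\sum_j\frac1{|x-x_j|}\,,\qquad
\phi_j=\frac Z{|x_j|}-\sum_{i\ne j}\frac1{|x_i-x_j|}\,,
\]
and $\cN(r)=\#\{j;\,|x_j|\ge r\}$. The function $\Phi$ is subharmonic in
$\R^3\setminus\{0\}$. For $r<|x|$ its mean over $B(x,r)$ is denoted by
$\Phi_r(x)$. This mean increases with $r$, and
\begin{equation}\label{eq:mean}
\Phi\le\Phi_r,\qquad \phi_j\le\Phi_r(x_j)+\frac3{2r}\,,\qquad
|\nabla_{x_j}\Phi_r(x)|\le r^{-2}.
\end{equation}

By the charge of a function $u$ we mean $-\Delta u/4\pi$. For $s\ge0$ let
\[
G_s(x)=\big(\varrho^2+(|t|+s)^2\big)^{-1/2},\qquad
D_s=-\partial_sG_s=(|t|+s)\,G_s^3 .
\]
Thus $D_0=|t|/|x|^3$. Away from the origin the charges of $G_s$ and $D_s$ are
carried by $\Pi$, and their surface densities are, respectively,
\begin{equation}\label{eq:charges}
\frac{s}{2\pi(\varrho^2+s^2)^{3/2}}\qquad\text{and}\qquad
\frac{2s^2-\varrho^2}{2\pi(\varrho^2+s^2)^{5/2}}\ge-\frac1{2\pi\varrho^3}\,.
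\end{equation}

\subsection{Adding and removing an electron}

In this subsection $\Psi$ is any ground state of $H_N$.

\begin{lemma}\label{lem:var}
Let $F$ be a bounded real Lipschitz function of $X$. If $F$ is symmetric in the
variables other than $x_j$ then
\begin{equation}\label{eq:remove}
\E\big[F^2(I_N-\phi_j)\big]\le\E|\nabla F|^2 .
\end{equation}
If $f\in C_0^\infty(\R^2)$ is normalized, and $F$ is symmetric and vanishes
whenever some $x_j$ lies in the support of $f^a$, then
\begin{equation}\label{eq:add}
\E\Big[F^2\Big(\int_{\Omega_a}\Phi|f^a|^2-\|\nabla f\|^2-I_{N+1}\Big)\Big]
\le\E|\nabla F|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalue equation holds on the full tensor product. Testing it with
$F^2\Psi$ one finds that the energy of $F\Psi$ is $E_N\E F^2+\E|\nabla F|^2$. In
the first case $F\Psi$ is antisymmetric in $N-1$ variables and $T_j\ge0$, so this
energy is at least $\E[F^2(E_{N-1}-\phi_j)]$. In the second case give $f^a$ a
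fixed spin and use $F\Psi\wedge f^a$ as a trial vector for $H_{N+1}$. The $N+1$
terms of the wedge product are supported on essentially disjoint sets. Hence the
squared norm is $\E F^2$, and the energy exceeds that of $F\Psi$ by
$\E[F^2(\|\nabla f\|^2-\int\Phi|f^a|^2)]$.
\end{proof}

Suppose that $w\ge0$ grows at most linearly and $\sqrt w$ is Lipschitz. From
(\ref{eq:remove}), by truncation of $w$ and monotone convergence, one gets
\begin{equation}\label{eq:weight}
\E\sum_jw(x_j)(I_N-\phi_j)\le\E\sum_j|\nabla\sqrt w\,(x_j)|^2 .
\end{equation}
The next lemma is an adaptation of Lieb's argument \cite{lieb84}.

\begin{lemma}\label{lem:crude}
One has $\E\sum_j\varrho_j^{-1}\le4NZ$ and $N\le12Z$.
\end{lemma}

\begin{proof}
Since $T-2Z/\varrho\ge-4Z^2$, we have
$0\ge E_N\ge-4Z^2N+Z\,\E\sum_j\varrho_j^{-1}$. Now take $w=\varrho+1/Z$ in
(\ref{eq:weight}). Then $w(x)+w(y)\ge|x-y|$ on $\Omega_a$,
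$Zw/|x|\le Z+1/\varrho$ and $|\nabla\sqrt w|^2\le Z/4$. Consequently
$N(N-1)/2\le NZ+4NZ+NZ/4$.
\end{proof}

\begin{lemma}\label{lem:far}
Suppose $0\le N\le Z-1$ and put $\beta(R)=\E\sum_{|x_j|\le8R}|x_j|^2/R^2$. If
$R\ge C$ and $\beta(R)\le c$ then $I_{N+1}\ge1/(4R)$.
\end{lemma}

\begin{proof}
Choose $f$ even, supported in $R\le\varrho\le2R$, with $\|\nabla f\|\le C/R$. Let
$0\le\zeta\le1$ be equal to $1$ for $R/2\le|x|\le6R$ and supported in
$R/4\le|x|\le8R$, with $|\nabla\zeta|\le C/R$. For $F=(1-\sum_j\zeta(x_j))_+$ one
has $1-C\beta\le\E F^2\le1$ and $\E|\nabla F|^2\le C\beta/R^2$.

Let $R\le|x|\le3R$. If $|y|\ge6R$ then $|x-y|\ge|x|$. If $|y|\le R/2$ then the
mean of $|x-y|^{-1}$ and $|x+y|^{-1}$ is at most $|x|^{-1}+C|y|^2/R^3$. Therefore
(\ref{eq:add}) gives
\[
I_{N+1}\ge(1-C\beta)\frac{Z-N}{3R}-\frac{C\beta}{R}-\frac{C(1+\beta)}{R^2}\,.
\qedhere
\]
\end{proof}

Note that $\beta(R)\to0$ as $R\to\infty$. By induction one recovers Zhislin's
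theorem in the form we need: $H_N$ has a ground state for every $N\le Z$.

Further we use a simple estimate of Agmon type. Distances between configurations
are Euclidean.

\begin{lemma}\label{lem:agmon}
Let $S$ be a measurable set of configurations, $s,\lambda>0$, and
$F=\sinh\big(\lambda(s-\dist(X,S))_+\big)$. If
$\lambda^2\E F^2\le\E|\nabla F|^2$ then
\[
\PP(S)\sinh^2(\lambda s)\le\PP\big(\dist(X,S)<s\big).
\]
\end{lemma}

\begin{proof}
Almost everywhere, $|\nabla F|^2-\lambda^2F^2$ equals
$-\lambda^2\sinh^2(\lambda s)$ where the distance is zero, is at most $\lambda^2$
where it lies in $(0,s)$, and vanishes elsewhere.
\end{proof}

\subsection{The core of the atom}

Put $\kappa=q/2$, and let $\rho^\TF$ be the probability density on $\R^2$ with
the Fourier transform $\kappa/(\kappa+|k|)$. It is positive, being the charge of
$\int_0^\infty\kappa e^{-\kappa s}G_s\dd s$. Hence
\begin{equation}\label{eq:PhiTF}
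\Phi^\TF:=\frac1{|x|}-\rho^\TF*\frac1{|x|}=\int_0^\infty e^{-\kappa s}D_s\dd s .
\end{equation}
On $\Pi$ the Fourier transform of $G_\epsilon$ is $2\pi e^{-\epsilon|k|}/|k|$. It
follows that $\rho^\TF=q\Phi^\TF/4\pi$ on $\Pi$, so $\rho^\TF$ is the neutral
Thomas-Fermi minimizer of \cite{nps}, in our units. For $0\le\epsilon\le1$
define, on $\R^2$,
\[
V_\epsilon=\frac1\varrho-\rho^\TF*G_\epsilon
=\frac1\varrho-\int_0^\infty\kappa e^{-\kappa s}G_{s+\epsilon}\dd s,\qquad
\cD_\epsilon(\nu)=\frac12\int(\nu*G_\epsilon)\dd\nu .
\]
One has $0\le V_\epsilon\le C\varrho^{-3}$ and
$0\le1/\varrho-V_\epsilon\le C\varrho^{-1/2}$. The quadratic forms $\cD_\epsilon$
are positive and decrease with $\epsilon$.

We quote two results from \cite{nps}; here $\Tr[\,\cdot\,]_-$ is the sum of the
negative eigenvalues in $L^2(\R^2)$. By Theorem~3 of that paper, for fixed
$\epsilon$ and $Z\to\infty$,
\begin{equation}\label{eq:nps1}
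\Tr[-\Delta-ZV_\epsilon]_--\Tr[-\Delta-ZV_0]_-
=-\frac{Z^2}{8\pi}\int(V_\epsilon^2-V_0^2)+o(Z^2).
\end{equation}
By its Theorems~1 and 3, if $a=0$, $Z\to\infty$ and $\liminf N/Z\ge1$ then
\begin{equation}\label{eq:nps2}
E_N\le q\Tr[-\Delta-ZV_0]_--Z^2\cD_0(\rho^\TF)+o(Z^2).
\end{equation}
In \cite{nps} this is written for $q=1$. It is obtained from Lieb's variational
principle \cite{lieb81} by evaluating
$\Tr(-\Delta-Z/\varrho)\gamma+\cD_0(\rho_\gamma)$ on the density matrices of
\cite[Section~4]{nps}. To pass to any $q$, take the matrix belonging to the
charge $Z/q$, shrink lengths by the factor $q$ and tensor with the identity in
$\mathbb C^q$. Both this functional and the right hand side of (\ref{eq:nps2})
are then multiplied by $q^3$.

\begin{proposition}\label{prop:core}
Consider a sequence of ground states with $Z\to\infty$ and $\liminf N/Z\ge1$.
Then $N/Z\to1$ and $I_N=o(Z)$. Moreover, for every fixed $R_0\ge2$, with
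probability tending to one,
\begin{equation}\label{eq:core}
|\Phi_1(x)-pD_0(x)|\le CpR_0^{-3}\qquad\text{for all }x\text{ with }|x|=R_0 .
\end{equation}
\end{proposition}

\begin{proof}
First we extend (\ref{eq:nps2}) to $a>0$. A planar state of $N\le12Z$ electrons
with energy at most $1$ has kinetic energy $O(Z^2\ln Z)$, as one sees by summing
the lowest $N$ eigenvalues of $-\Delta/2-Z/\varrho$. Put all its electrons in the
first transversal mode. The repulsion does not increase, and by (\ref{eq:dst})
the attraction changes by $O(a|\ln a|Z^3\ln Z)=o(Z^2)$.

Fix $\epsilon>0$ and let $\nu=\sum_j\delta_{x_j'}$. If $a\le\epsilon$ then
$|x_i-x_j|^{-1}\ge G_\epsilon(x_i'-x_j')$. Completing the square we get
\[
H_N\ge\sum_j\big(T_j-ZV_\epsilon(x_j')\big)+\cD_\epsilon(\nu-Z\rho^\TF)
-Z^2\cD_0(\rho^\TF)-\frac N{2\epsilon}\,.
\]
The sum is at least $q\Tr[-\Delta-ZV_\epsilon]_-$, since the higher transversal
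modes are shifted by at least $3\pi^2/a^2\ge Z^2$. By (\ref{eq:nps1}) and
(\ref{eq:nps2}),
\[
\limsup\E\,\cD_1(\nu/Z-\rho^\TF)\le\frac q{8\pi}\int(V_\epsilon^2-V_0^2),
\]
and the right hand side tends to zero with $\epsilon$. Consequently
\begin{equation}\label{eq:vague}
\frac1Z\int g\dd\nu\to\int g\,\rho^\TF\qquad\text{in probability}
\end{equation}
if $\hat g\in C_0^\infty(\R^2)$. As $N/Z$ is bounded, this extends to all
continuous $g$ vanishing at infinity. The functions $\Phi_1/Z$ are equicontinuous
on $|x|=R_0$, and replacing each $x_j$ by $x_j'$ changes them by $O(a)$. So they
converge there uniformly, in probability, to the mean of $\Phi^\TF$ over
$B(x,1)$. Now (\ref{eq:core}) follows from (\ref{eq:PhiTF}), because $p=Z/\kappa$
and $|D_s(y)-D_0(x)|\le C(1+s)R_0^{-3}$ for $y\in B(x,1)$.

Next let $0<\epsilon<1$ and take any $R$ so large that
$\int_{\varrho<\epsilon R/2}\rho^\TF>1-\epsilon$. Let $0\le\chi\le1$ vanish for
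$|x|\le R$ and be equal to $1$ for $|x|\ge2R$, with $|\nabla\chi|\le C/R$. Put
$k=\sum_j\chi(x_j)^2$ and $k_0=\#\{j;\,|x_j|\le\epsilon R\}$. Inequality
(\ref{eq:weight}) with $w=|x|\chi^2$ and the triangle inequality imply
\[
RI_N\,\E k+\frac12\,\E k^2\le
\E\Big[k\Big(Z+\frac12-\frac{k_0}{1+\epsilon}\Big)\Big]+\frac{CN}R\,.
\]
By (\ref{eq:vague}), $k_0\ge(1-\epsilon)Z$ with probability tending to one. Hence
$\E k^2\le(C\epsilon+o(1))Z^2$ and, again by (\ref{eq:vague}),
$N\le\E k+(1+o(1))Z$. This shows that $N/Z\to1$. Finally, $\liminf\E k/Z>0$ since
$\rho^\TF>0$, so the same inequality gives $\limsup I_N/Z\le1/R$.
\end{proof}

\subsection{Local bounds outside the core}

Let $\Psi$ be a ground state of $H_N$, $N\ge1$, and let $m$, $\mu$ be numbers
such that
\begin{equation}\label{eq:A}
m\ge1,\qquad N\le Z+m,\qquad I_{N+1}\le\mu\le m^2/p .
\end{equation}
We introduce
\[
L=\frac pm\,,\qquad n(r)=\frac pr+m,\qquad v(r)=\frac{n(r)}r\,,\qquad
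\Lambda=\max\Big\{1,\ \sup_{x\ne0}\frac{\Phi(x)}{v(|x|)}\Big\}.
\]
The random variable $\Lambda$ does not exceed $\max\{1,Z/m\}$. By Newton's
theorem, $r$ times the mean of $\Phi$ over the sphere $|x|=r$ equals
$Z-N+\sum_j(1-r/|x_j|)_+$. Hence $\cN(2r)/2\le m+\Lambda n(r)$, and so
\begin{equation}\label{eq:count}
\cN(r)\le8\Lambda n(r)\qquad\text{for all }r>0 .
\end{equation}

For a parameter $K$ we further put
\begin{gather*}
\omega(r)=\min\{r,Kn(r)\}^{-1/8},\qquad \ell(r)=r\omega(r),\qquad
\delta(r)=K\omega(r)v(r),\\
\tau(r)=\min\big\{r^{1/16},\ \big(Kn(r)(1+r/L)\big)^{1/2}\big\}.
\end{gather*}
All these functions change by bounded factors when $r$ is doubled. In the next
two lemmas they are evaluated at $r=R$, and $K,R\ge C_0$ where $C_0$ is a large
constant. In particular $\omega$ is small. Set $k=\min\{12Z,32Kn\}$. If
$\Lambda\le K$ then $\cN(R/4)\le k$. Moreover, since $N\le Cp$ and $nR/p=1+R/L$,
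\begin{equation}\label{eq:farexp}
\delta^{3/2}R^2N^{-1/2}\ge c\,\omega^{3/2}Kn\,(1+R/L)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:upper}
There is an absolute constant $\alpha\in(0,1]$ such that, apart from an event of
probability at most $Ce^{-c\tau}$, the inequality $\Lambda\le K$ implies
\[
\Phi(x)\le\mu+CKv\,(\omega+|t|/R)^\alpha\qquad\text{for }R\le|x|\le2R .
\]
\end{lemma}

\begin{proof}
Put $b=\ell/(8\sqrt k)$. Then $b\ge Z^{-1/2}\ge a$. Call a point $y\in\Pi$ with
$R/2\le|y|\le4R$ a hole if $B(y,4b)$ contains no electron. A hole is bad if
$\Phi>\mu+\delta$ everywhere in $B(y,2b)$, and good otherwise. Let $S_y$ be the
event that $\Lambda\le K$ and $y$ is a bad hole.

Move a configuration from $S_y$ by a distance less than $s\le b$. The ball
$B(y,3b)$ stays empty. Treating the electrons with $|x_j|\ge R/4$ and the others
separately, one finds from the Schwarz inequality that $\Phi$ changes in
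$B(y,2b)$ by at most $Cs(\sqrt k/b^2+\sqrt N/R^2)$. This is less than $\delta/2$
for
\[
s=c\min\big\{b,\ \delta b^2k^{-1/2},\ \delta R^2N^{-1/2}\big\}.
\]
Observe that
\begin{equation}\label{eq:nearexp}
b^2\delta\ge c\,\omega^3R\ge cR^{5/8},\qquad
\delta^{3/2}b^2k^{-1/2}\ge c\,\omega^{7/2}R^{1/2}\ge cR^{1/16}.
\end{equation}
So there is a normalized $f$, supported within the distance $b$ from $y$, with
$\|\nabla f\|^2\le C/b^2\le\delta/4$. By (\ref{eq:add}), Lemma~\ref{lem:agmon}
applies to $S_y$ with $\lambda^2=\delta/4$. From (\ref{eq:farexp}) and
(\ref{eq:nearexp}) we get $\lambda s\ge c\tau$, whence $\PP(S_y)\le Ce^{-c\tau}$.

By Fubini's theorem and Markov's inequality, the probability that $\Lambda\le K$
and the bad holes have area greater than $\pi\ell^2/4$ is at most
$C\omega^{-2}e^{-c\tau}$. The factor $\omega^{-2}\le\tau^4$ can be absorbed.
Discard this event and suppose $\Lambda\le K$. The points of the annulus which
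are not holes have area at most $16\pi b^2k=\pi\ell^2/4$. Thus good holes fill at
least one half of every disk of radius $r\ge\ell$ lying in the annulus.

Fix $x_0\in\Pi$ with $0.9R\le|x_0|\le2R$ and put
$M(r)=\sup_{B(x_0,r)}(\Phi-\mu-\delta)_+$. Let $\ell\le r\le R/20$. The function
$u=M(4r)+\mu+\delta-\Phi$ is nonnegative and superharmonic in $B(x_0,4r)$. If
$y\in B(x_0,r)$ is a good hole then $u$ is harmonic in $B(y,4b)$, and
$u\ge M(4r)$ at some point of $B(y,2b)$. By the Harnack inequality,
$u(y)\ge cM(4r)$. Choose a compact set of such points $y$ with area at least
$\pi r^2/4$. The Green potential in $B(x_0,4r)$ of the area measure on this set
is continuous, is at most $Cr$, and is at least $cr$ in $B(x_0,r)$. Comparing $u$
with a multiple of it by the minimum principle, we find $u\ge cM(4r)$ in
$B(x_0,r)$. This means that $M(r)\le(1-c)M(4r)$, with an absolute constant $c$.

Iteration gives $M(r)\le C(r/R)^\alpha M(R/5)\le CKv(r/R)^\alpha$. If
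$|t|\le R/40$, take $x_0=x'$ and $r=\max\{\ell,2|t|\}$. Otherwise the assertion
follows directly from $\Lambda\le K$.
\end{proof}

\begin{lemma}\label{lem:lower}
Apart from an event of probability at most $Ce^{-c\tau}$, the inequality
$\Lambda\le K$ implies that for every $j$ with $R\le|x_j|\le2R$ there is
$z\in B(x_j,\ell)$ with $\Phi_\ell(z)>I_N-\delta$.
\end{lemma}

\begin{proof}
Let $S_j$ be the event that $\Lambda\le K$, $R\le|x_j|\le2R$ and
$\Phi_\ell\le I_N-\delta$ in $B(x_j,\ell)$. Put
$s=\min\{\ell,\delta\ell^2/(4\sqrt N)\}$. Note that
$\ell\delta=\omega^2Kn\ge3$. If $\dist(X,S_j)<s$ then (\ref{eq:mean}) yields
\[
\phi_j\le I_N-\delta+\frac{s\sqrt N}{\ell^2}+\frac3{2\ell}\le I_N-\frac\delta4\,.
\]
By (\ref{eq:remove}), Lemma~\ref{lem:agmon} applies to $S_j$ with
$\lambda^2=\delta/4$. Furthermore, $\dist(X,S_j)<s$ implies $|x_j|\ge R/2$ and
$\cN(R/2)\le k$. For a given $X$ this can happen for at most $k$ indices $j$.
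Therefore $\sum_j\PP(S_j)\le k/\sinh^2(\lambda s)$. Finally,
\[
\ell\sqrt\delta\ge R^{5/16}(Kn)^{1/2},\qquad
\delta^{3/2}\ell^2N^{-1/2}\ge c\,(Kn)^{9/16}(1+R/L)^{1/2},
\]
the latter by (\ref{eq:farexp}). Hence $\lambda s\ge c\max\{\tau,\sqrt k\}$, and
the lemma follows.
\end{proof}

From now on $v$, $\omega$ and $\ell$ are evaluated at $|x|$ unless indicated
otherwise. We say that $x$ is \emph{covered} if $|x-x_j|\le\ell(|x|)$ for some
$j$, and we put $\tilde\Phi(x)=\Phi_{\ell(|x|)}(x)$. For $|x|\ge C_0$ this
function is continuous, and it coincides with $\Phi$ at the points which are not
covered. At covered points $|t|\le2\omega|x|$.

\begin{proposition}\label{prop:local}
For $K,R_0\ge16C_0$ there is an event $\cG\subset\{\Lambda\le K\}$ with
\begin{equation}\label{eq:good}
\PP\big(\{\Lambda\le K\}\setminus\cG\big)\le C\exp(-cR_0^{1/16})+C\exp(-c\sqrt K)
\end{equation}
on which, for $|x|\ge R_0$,
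\begin{align}
\Phi(x)&\le\mu+CK\omega^\alpha v&&\text{if }x\in\Pi,\label{eq:U}\\
\tilde\Phi(x)&\ge\mu-C(\mu-I_N)_+-CK\omega^\alpha v&&\text{if $x$ is covered},
\label{eq:L1}\\
\tilde\Phi(x)&\ge-CKm/|x|-CK\omega^\alpha v&&\text{if $x$ is covered}.
\label{eq:L2}
\end{align}
\end{proposition}

\begin{proof}
Remove from $\{\Lambda\le K\}$ the exceptional events of Lemmas~\ref{lem:upper}
and \ref{lem:lower} for $R=2^iR_0$, $i\ge-4$. Since $n(R)(1+R/L)\ge L/R+R/L$, the
sum of their probabilities is bounded as in (\ref{eq:good}). Inequality
(\ref{eq:U}) is immediate.

Let $x$ be covered. Lemma~\ref{lem:lower} provides a point $z$ and a radius
$\ell'$ comparable to $\ell$ such that $\Phi_{\ell'}(z)\ge I_N-CK\omega v$, and
such that a ball $B=B(z,C\ell)$ contains $B(z,\ell')$ and $B(x,\ell)$. Suppose
that $\Phi\le M$ in $B$. Then $M-\Phi$ is nonnegative and superharmonic in $B$.
Its mean over $B(x,\ell)$ is at most $C$ times its mean over $B$, which in turn
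is at most its mean over $B(z,\ell')$. Hence
\[
\tilde\Phi(x)\ge M-C(M-I_N+CK\omega v).
\]
By Lemma~\ref{lem:upper} one can take $M=\mu+CK\omega^\alpha v$, and this gives
(\ref{eq:L1}). One can also take $M=CK(m/|x|+\omega^\alpha v)$. Indeed,
$\mu\le m/|x|$ if $|x|\le L$, while $\Phi\le CKv\le CKm/|x|$ in $B$ if
$|x|\ge L$. As $I_N\ge0$, this gives (\ref{eq:L2}).
\end{proof}

\section{The outer region of a large atom}\label{sec:global}

\subsection{Comparison functions}

Recall that the equilibrium measure of $\DD_s$ is the probability measure with
the density $e_s=(2\pi s)^{-1}(s^2-\varrho^2)^{-1/2}$, $\varrho<s$. Its potential
$U_s$ is continuous, equals $\pi/(2s)$ on $\DD_s$ and satisfies
$0\le U_s\le\pi/(2\max\{s,|x|\})$. For $0<d\le\infty$ define
\[
Y_d=D_0+\frac4\pi\int_d^\infty U_s\,\frac{\mathrm{d}s}{s^2}\,.
\]

\begin{lemma}\label{lem:Y}
In $\R^3\setminus\{0\}$ the function $Y_d$ is continuous and subharmonic. Its
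charge is carried by $\DD_d$ and has the density $-\sigma_d$, where
\[
\sigma_d=\frac1{\pi^2\varrho^3}\Big(\arccos\frac\varrho d
+\frac\varrho d\sqrt{1-\frac{\varrho^2}{d^2}}\,\Big).
\]
One has $D_0\le Y_d\le D_0+\min\{d^{-2},2/(d|x|)\}$, and $Y_d=d^{-2}$ on
$\DD_d\setminus\{0\}$. Moreover, $|x|Y_d(x)\to4/(\pi d)$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
The substitution $s=\varrho/\cos\vartheta$ gives
$(4/\pi)\int_0^de_ss^{-2}\dd s=\sigma_d$. In particular
$\sigma_\infty=1/(2\pi\varrho^3)$. By (\ref{eq:charges}) the charge of $Y_d$ has
the density $-\sigma_\infty+(\sigma_\infty-\sigma_d)$. The other assertions
follow from the properties of $U_s$ by integration and dominated convergence.
\end{proof}

The second function serves to absorb the errors in Proposition~\ref{prop:local}.
Put
\[
\gamma=\alpha/8,\qquad\varepsilon=R_0^{-\gamma}+(Km)^{-\gamma}.
\]

\begin{lemma}\label{lem:W}
Suppose $R_0\le L$. There is a continuous function $W$ with $0<W\le Cv$ such that
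\begin{itemize}
\item[(i)] $W\ge cv$ for $|x|=R_0$, and $\varepsilon W\ge c\,\omega^\alpha v$ for
$|x|\ge R_0$;
\item[(ii)] $W$ is superharmonic outside $\DD_{L/2}$;
\item[(iii)] $pY_d-\theta W$ is subharmonic in $\R^3\setminus\{0\}$ whenever
$L\le d\le\infty$ and $0\le\theta\le c$.
\end{itemize}
\end{lemma}

\begin{proof}
For $0<r\le L$ put $W_r=p\,(D_r+12\,G_L/L)$. Clearly $0<W_r\le12v$, and
$W_r\ge cv$ if $r\le|x|\le2r$ or $|x|\ge L$. By (\ref{eq:charges}), the charge
density of $W_r$ is at least $-p/(2\pi\varrho^3)$ everywhere, and it is positive
for $\varrho\ge L/2$ because $5^{3/2}<12$. Define
\[
W=W_{R_0}+\varepsilon^{-1}\sum_r\omega(r)^\alpha\,W_r,
\]
where $r$ runs through the numbers $2^iR_0\le L$, $i\ge0$. Since
$\omega(r)^\alpha\le r^{-\gamma}+(KmL/r)^{-\gamma}$, the sum of all the
coefficients is bounded by a constant. This gives $W\le Cv$ and (ii). It gives
(iii) as well, for $\sigma_d\ge c\varrho^{-3}$ on $\DD_{d/2}$. To obtain (i), use
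the term with $r\le|x|<2r$ if $|x|\le L$, and use the first term and
$\omega^\alpha\le\varepsilon$ if $|x|\ge L$.
\end{proof}

\subsection{The limit of the screened potential for large $Z$}

We first remove the condition $\Lambda\le K$ under which the local bounds were
derived. The point is that these bounds improve on it.

\begin{proposition}\label{prop:moment}
Under the assumption (\ref{eq:A}) one has $\E\Lambda^2\le C$.
\end{proposition}

\begin{proof}
Let $K$ be large and $R_0=\sqrt K$. We claim that $\Lambda\le K/2$ on $\cG$. We
may assume $L\ge R_0$, since $\Lambda\le\max\{1,qL/2\}$. For $|x|\le R_0$ we have
$\Phi\le Z/|x|\le CR_0v$. Together with (\ref{eq:U}), Lemma~\ref{lem:W}(i) and
$\mu\le m/L$ this shows that
\[
\Phi\le\frac m{|x|}+C(R_0+K\varepsilon)W
\]
on the sphere $|x|=R_0$ and on the part of $\DD_L$ outside it. In the rest of the
region $|x|>R_0$ the right hand side is superharmonic, and both sides vanish at
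infinity. By the maximum principle the inequality holds for all $|x|\ge R_0$.
Hence $\Lambda\le C(R_0+K\varepsilon)\le CK^{1-\gamma/2}$, which proves the
claim. Now (\ref{eq:good}) gives $\PP(K/2<\Lambda\le K)\le C\exp(-cK^{1/32})$,
and it remains to sum over dyadic values of $K$.
\end{proof}

\begin{proposition}\label{prop:profile}
Consider a sequence of ground states, with numbers $m$, $\mu$ satisfying
(\ref{eq:A}), such that $m\to\infty$, $m/Z\to0$ and $|N-Z|\le m$. Put
$d=\sqrt{p/\mu}\in[L,\infty]$. For every $\eta>0$ there are $R_0$ and $A$ such
that eventually, with probability at least $1-\eta$,
\begin{align}
\Phi&\le pY_d+\eta v&&\text{for }|x|\ge R_0,\label{eq:P1}\\
\Phi&\ge pD_0-\eta v-Am/|x|&&\text{for }|x|\ge R_0,\ |t|\ge\eta|x|.\label{eq:P2}
\end{align}
If $I_N\ge(1-o(1))\mu$ then on the same event also
\begin{equation}\label{eq:P3}
\Phi\ge pY_d-\eta v\qquad\text{for }|x|\ge R_0,\ |t|\ge\eta|x| .
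\end{equation}
\end{proposition}

\begin{proof}
Put $\theta=C_1K\varepsilon$, where $C_1$ is a large constant. We choose $K$
large, then $R_0$ large in dependence on $K$, and then go far enough in the
sequence. By Propositions~\ref{prop:core}, \ref{prop:local} and
\ref{prop:moment}, the event that $\cG$ occurs and (\ref{eq:core}) holds then has
probability at least $1-\eta$. Since $m$ and $L$ tend to infinity, we may assume
that $\theta$ is as small as we please and that $d^{-2}\le L^{-2}\le R_0^{-3}$.
Consequently
\begin{equation}\label{eq:sphere}
|\Phi_1-pY_d|\le CpR_0^{-3}\le\theta W\qquad\text{for }|x|=R_0 .
\end{equation}

On $\DD_d\setminus\{0\}$ one has $pY_d=\mu$. By (\ref{eq:sphere}), (\ref{eq:U})
and Lemma~\ref{lem:W}(i), the inequality $\Phi\le pY_d+\theta W$ holds on the
sphere $|x|=R_0$ and on the part of $\DD_d$ outside it. Its right hand side is
superharmonic outside $\DD_d$. The maximum principle extends the inequality to
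all $|x|\ge R_0$, and (\ref{eq:P1}) follows.

For (\ref{eq:P3}) consider $u=(1-\theta)pY_d-\theta W$, which is subharmonic by
Lemma~\ref{lem:W}(iii). On the sphere $|x|=R_0$ we have
$\tilde\Phi\ge\Phi_1\ge u$, because $\ell\ge1$. At a covered point with
$|x|\ge R_0$ we have $pY_d\le\mu+2\omega v$. Eventually
$C(\mu-I_N)_+\le\theta\mu$, so that by (\ref{eq:L1})
\[
u\le(1-\theta)\mu+2\omega v-\theta W\le\tilde\Phi .
\]
On the open set of the remaining points with $|x|>R_0$ the function
$\tilde\Phi=\Phi$ is harmonic. We have just seen that $\tilde\Phi\ge u$ on the
boundary of this set, and both functions vanish at infinity. Hence $\Phi\ge u$ on
this set. For large $K$ and $R_0$ no point with $|t|\ge\eta|x|$ is covered. As
$pY_d+W\le Cv$, we obtain (\ref{eq:P3}).

The proof of (\ref{eq:P2}) is the same, with $u=pD_0-\theta W-CKm/|x|$ and with
(\ref{eq:L2}) in place of (\ref{eq:L1}).
\end{proof}

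For every configuration, $|x|\Phi(x)\to Z-N$ as $|x|\to\infty$, while
$|x|v\to m$. Take one configuration in the above event and let $x$ tend to
infinity along the $t$ axis. Under the assumptions of
Proposition~\ref{prop:profile} we conclude that
\begin{align}
Z-N&\le\frac4\pi\sqrt{p\mu}+o(m),\label{eq:Q1}\\
Z-N&\ge\frac4\pi\sqrt{p\mu}-o(m)\qquad\text{if }I_N\ge(1-o(1))\mu.\label{eq:Q2}
\end{align}

\subsection{The excess charge and the ionization energies}

In the following three theorems all bounds and limits are uniform in the width
$a\in[0,Z^{-2}]$ and in the choice of the ground states.

\begin{theorem}\label{thm:charge}
There is a constant $C$, depending only on $q$, such that $H_N$ has no ground
state if $Z\ge1$ and $N>Z+C$. In particular, $E_N=E_{N-1}$ for all such $N$.
\end{theorem}

\begin{proof}
Let $N$ be the largest number for which a ground state exists. It is finite by
Lemma~\ref{lem:crude}, and $I_{N+1}=0$. Suppose that $m=N-Z\to\infty$ along a
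sequence. Then $Z\to\infty$ by Lemma~\ref{lem:crude}, and $m/Z\to0$ by
Proposition~\ref{prop:core}. Thus (\ref{eq:Q2}) applies with $\mu=0$. It gives
$-m\ge-o(m)$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:energy}
If $Z-1<N\le Z$ then $c/Z\le I_N\le C/Z$. If $m=Z-N\to\infty$ and $m/Z\to0$ then
\begin{equation}\label{eq:Im}
I_N=(1+o(1))\,\frac{\pi^2q}{32}\,\frac{m^2}Z\,,\qquad
E_N-E_{\lfloor Z\rfloor}=(1+o(1))\,\frac{\pi^2q}{96}\,\frac{m^3}Z\,.
\end{equation}
\end{theorem}

\begin{proof}
We begin with the upper bounds. Consider a sequence with $Z\to\infty$ and
$\liminf N/Z\ge1$. Choose $N'\ge N$ so that $\mu=I_{N'}$ is maximal; in this way
no convexity of $E_N$ is needed. Suppose that $p\mu\to\infty$. Then $H_{N'}$ has
a ground state, $I_{N'+1}\le\mu$, and by Proposition~\ref{prop:core} the number
$m'=\max\{|Z-N'|,\sqrt{p\mu}\}$ is $o(Z)$. Apply (\ref{eq:Q2}) to $N'$ and $m'$.
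Since $Z-N'\ge-C$ by Theorem~\ref{thm:charge}, the result is
\[
\frac4\pi\sqrt{p\mu}\le(1+o(1))(Z-N')\le(1+o(1))(Z-N).
\]
In particular, $p\mu\to\infty$ forces $Z-N\to\infty$. Recall that $I_N\le\mu$,
and that $I_N\le Z^2$, which takes care of bounded $Z$. It follows that for every
$M$,
\begin{equation}\label{eq:Ibounded}
\sup\{ZI_N;\ Z\ge1,\ N\ge Z-M\}<\infty .
\end{equation}
It also follows that $I_N\le(1+o(1))\pi^2m^2/(16p)$ in the situation of
(\ref{eq:Im}), this being trivial along subsequences on which $p\mu$ is bounded.

In the same situation take a ground state of $H_{N-1}$. As $\pi^2<16$, it
satisfies (\ref{eq:A}) with $m+1$ in place of $m$ and with $\mu=I_N$. Then
(\ref{eq:Q1}) gives $I_N\ge(1-o(1))\pi^2m^2/(16p)$. This proves the first formula
in (\ref{eq:Im}). The second one follows by summation, with (\ref{eq:Ibounded})
used for the first few terms.

Finally let $Z-1<N\le Z$. We apply Lemma~\ref{lem:far} to a ground state of
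$H_{N-1}$. If $N=1$ then $\beta=0$. Otherwise, by (\ref{eq:Ibounded}), this state
satisfies (\ref{eq:A}) with a constant $m$. Hence $\E\cN(r)\le C(Z/r+1)$ by
(\ref{eq:count}) and Proposition~\ref{prop:moment}, and
\[
\sum_{i\ge0}\beta(2^iZ)\le C\,\E\sum_j\min\Big\{1,\frac{|x_j|^2}{Z^2}\Big\}
=\frac C{Z^2}\int_0^Z2r\,\E\cN(r)\dd r\le C .
\]
So the assumptions of Lemma~\ref{lem:far} hold for some $R=2^iZ$ with $i\le C$.
Thus $I_N\ge c/Z$.
\end{proof}

\subsection{The size of atoms and the shape of ions}

For a ground state $\Psi$ define the radius $R_\Psi$ as the least $R$ with
$\int_{\varrho>R}\rho_\Psi\le1/2$.

\begin{theorem}\label{thm:size}
(i) Let $N=Z$. Then $cZ\le R_\Psi\le CZ$ and $\int_{\varrho>R}\rho_\Psi\le CZ/R$
for all $R>0$. If $R\to\infty$ and $R/Z\to0$ then
\begin{equation}\label{eq:tail}
\int_{\varrho>R}\rho_\Psi=(1+o(1))\,\frac{2Z}{qR}\,.
\end{equation}
(ii) Let $m=Z-N\to\infty$ and $m/Z\to0$, and put $R=8Z/(\pi qm)$. Then for every
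bounded continuous function $g$ on $\R^2$ which vanishes near the origin,
\[
\frac1m\int g(x'/R)\,\rho_\Psi(x')\dd x'\ \to\
\int_{\varrho<1}g(x')\,
\frac{\arccos\varrho+\varrho\sqrt{1-\varrho^2}}{4\pi\varrho^3}\dd x' .
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:energy} and (\ref{eq:Ibounded}), in both cases (\ref{eq:A})
holds with $\mu=I_{N+1}$, and $I_N\ge cm^2/p$. Here $m$ is a constant in case
(i). Let us show that
\begin{equation}\label{eq:tight}
\E\cN(2r)\le Cp/r\qquad\text{for all }r>0 .
\end{equation}
For $r\le1$ this is trivial, and for $r\le L$ it follows from (\ref{eq:count})
and Proposition~\ref{prop:moment}. Let $r\ge\max\{1,L\}$. If $|x_j|\ge r$ then
(\ref{eq:mean}), used with the radius $|x_j|/2$, gives $\phi_j\le C\Lambda m/r$.
Take $w=\chi^2$ in (\ref{eq:weight}), where $\chi$ increases linearly from $0$ to
$1$ between $|x|=r$ and $|x|=2r$. We get
\[
I_N\,\E\cN(2r)\le\frac{Cm}r\,\E[\Lambda\,\cN(r)]\le\frac{Cm^2}r\,,
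\]
and (\ref{eq:tight}) is proven. It contains both upper bounds in (i).

Now we identify the limits. In case (i) we replace $m$ by a sequence with
$m\to\infty$ and $mR/Z\to0$. Then (\ref{eq:A}) remains valid, $R/L\to0$ and
$d/R\to d_*=\infty$. In case (ii) formula (\ref{eq:Im}) shows that
$I_N\ge(1-o(1))\mu$ and $d/R\to d_*=1$, and we have $R/L=4/\pi$. Put
$u(x)=R^2\Phi(Rx)/p$ and note that $R^2Y_d(Rx)=Y_{d/R}(x)$. Apply
Proposition~\ref{prop:profile} with $\eta$ tending to zero slowly enough, using
(\ref{eq:P2}) in case (i) and (\ref{eq:P3}) in case (ii). We obtain events of
probability tending to one with the following property. For any choice of
configurations in them, the functions $u$ are locally uniformly bounded above in
$\R^3\setminus\{0\}$ and converge to $Y_{d_*}$ at every point outside $\Pi$.

A sequence of subharmonic functions on a connected open set which is locally
uniformly bounded above either tends to $-\infty$ locally uniformly or has a
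subsequence converging in $L^1_{\mathrm{loc}}$ \cite[Theorem~4.1.9]{hormander}.
Hence $u\to Y_{d_*}$ in $L^1_{\mathrm{loc}}(\R^3\setminus\{0\})$. Taking
Laplacians and using Lemma~\ref{lem:Y} we find that
\[
\frac Rp\sum_jg(x_j'/R)\to\int_{\DD_{d_*}}g\,\sigma_{d_*}\qquad
\text{in probability}
\]
for continuous $g$ with compact support in $\R^2\setminus\{0\}$. By
(\ref{eq:count}) and Proposition~\ref{prop:moment} the left hand side has bounded
second moments, so its expectation converges too. By (\ref{eq:tight}) the
convergence of the expectations extends to bounded continuous $g$ vanishing near
the origin. This proves (ii), where $p/R=\pi m/4$. It also proves
(\ref{eq:tail}), since $\int_{\varrho>1}\sigma_\infty=1$ and the limit measure
does not charge the unit circle.

It remains to bound $R_\Psi$ from below in case (i). Lemma~\ref{lem:crude} gives
$R_\Psi\ge1/(8Z)$, which suffices for bounded $Z$. Suppose that $Z\to\infty$ and
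$R_\Psi/Z\to0$ along a sequence. Then (\ref{eq:tail}) with $R=R_\Psi+\sqrt Z$
contradicts the definition of $R_\Psi$.
\end{proof}

The constants in these theorems are not explicit, because the remainders in
(\ref{eq:nps1}) and (\ref{eq:nps2}) are not. For a layer of fixed width and
$Z\to\infty$ the core of the atom becomes three-dimensional and
Proposition~\ref{prop:core} has to be replaced. That regime is not treated here.

\begin{thebibliography}{99}

\bibitem{agmon} S.~Agmon. \emph{Lectures on Exponential Decay of Solutions of
Second-Order Elliptic Equations}. (Princeton University Press, Princeton, 1982).

\bibitem{br} V.~S.~Buyarov and E.~A.~Rakhmanov. Families of equilibrium measures
in an external field on the real axis. \emph{Sb. Math.} \textbf{190}, 791--802,
1999.

\bibitem{dosw} P.~Dragnev, R.~Orive, E.~B.~Saff and F.~Wielonsky. Riesz energy
problems with external fields and related theory. arXiv:2104.03733.

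\bibitem{dst} P.~Duclos, P.~\v S\v tov\'\i\v cek and M.~Tu\v sek. On the
two-dimensional Coulomb-like potential with a central point interaction.
arXiv:1006.5952.

\bibitem{fs} C.~L.~Fefferman and L.~A.~Seco. Asymptotic neutrality of large ions.
\emph{Commun. Math. Phys.} \textbf{128}, 109--130, 1990.

\bibitem{hs} M.~Handrek and H.~Siedentop. On the maximal excess charge of the
Chandrasekhar-Coulomb Hamiltonian in two dimensions. arXiv:1206.5192.

\bibitem{hormander} L.~H\"ormander. \emph{The Analysis of Linear Partial
Differential Operators I}. (Springer-Verlag, Berlin, 1983).

\bibitem{lieb81} E.~H.~Lieb. Variational principle for many-fermion systems.
\emph{Phys. Rev. Lett.} \textbf{46}, 457--459, 1981.

\bibitem{lieb84} E.~H.~Lieb. Bound on the maximum negative ionization of atoms
and molecules. \emph{Phys. Rev.~A} \textbf{29}, 3018--3028, 1984.

\bibitem{lsst} E.~H.~Lieb, I.~M.~Sigal, B.~Simon and W.~Thirring. Approximate
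neutrality of large-$Z$ ions. \emph{Commun. Math. Phys.} \textbf{116}, 635--644,
1988.

\bibitem{nps} P.~T.~Nam, F.~Portmann and J.~P.~Solovej. Asymptotics for
two-dimensional atoms. \emph{Ann. Henri Poincar\'e} \textbf{13}, 333--362, 2012.
The numbering refers to arXiv:1102.4229.

\bibitem{oa1} OpenAI. Uniform excess charge for Coulomb molecules and the outer
radius of neutral atoms. Preprint, github.com/openai/math, 2026.

\bibitem{oa2} OpenAI. Generalized ionization energies for full Coulomb atoms;
Generalized outer-electron radii of neutral Coulomb atoms. Preprints,
github.com/openai/math, 2026.

\bibitem{sss} L.~A.~Seco, I.~M.~Sigal and J.~P.~Solovej. Bound on the ionization
energy of large atoms. \emph{Commun. Math. Phys.} \textbf{131}, 307--315, 1990.

\bibitem{solovej} J.~P.~Solovej. The ionization conjecture in Hartree-Fock
theory. \emph{Ann. of Math.} \textbf{158}, 509--576, 2003.

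\bibitem{stern} F.~Stern. Polarizability of a two-dimensional electron gas.
\emph{Phys. Rev. Lett.} \textbf{18}, 546--548, 1967.

\bibitem{tusek} M.~Tu\v sek. Atoms confined by very thin layers. arXiv:1205.2260.

\end{thebibliography}
\end{document}
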